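# Homoclinic Orbits that Destroy Inertial Manifolds in Reaction–Diffusion Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that reaction–diffusion systems in space dimension 3 and higher can fail to have an inertial manifold. On a cube or a torus, if the kinetics has a Shilnikov loop and the diffusion is small, then an arbitrarily $C^\infty$-small perturbation of the reaction term creates two solutions on the global attractor that approach each other faster than any exponential. It follows from the construction that all dissipative systems on a given domain have inertial manifolds if and only if the spectrum of its Laplacian has arbitrarily long gaps.

## 1 Introduction

The global attractor of a dissipative parabolic equation usually has finite dimension, but this does not mean that the dynamics on it is that of an ordinary differential equation. Inertial manifolds, introduced in [FST88], provide such a reduction. They are finite-dimensional invariant Lipschitz manifolds that contain the attractor and attract exponentially. Whether reaction–diffusion systems always have them has been a basic question of the theory (see the surveys [Ze14, Ze23]). In this paper we answer it in the negative.

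We consider the system
$$u_t=\nu\Delta u+f(x,u),\qquad x\in\Omega,\quad u\in\mathbb R^m,\quad \nu>0. \tag{1}$$
Here $\Omega$ is either a closed connected Riemannian manifold, or a cube or a smooth bounded connected domain with Neumann boundary conditions. The function $f$ is $C^\infty$ and *dissipative*: $f(x,u)\cdot u\le C-c|u|^2$ for some $C,c>0$. By the maximum principle, (1) defines a semiflow on $\mathcal C=C(\bar\Omega,\mathbb R^m)$ with a compact global attractor $\mathcal A$, which is the union of all bounded solutions defined for $t\in\mathbb R$. We write $\|\cdot\|$ for the norm of $\mathcal C$. A finite-dimensional *Lipschitz submanifold* of $L^2$ is a set that is locally the graph of a Lipschitz map from a finite-dimensional subspace to a closed complement.

Let $0=\mu_0<\mu_1\le\dots$ be the eigenvalues of $-\nu\Delta$, with orthonormal eigenfunctions $e_k$. Let $G=G(\Omega)$ be the supremum of the gaps in the spectrum of $-\Delta$, so that $\mu_{k+1}-\mu_k\le\nu G$. If $G=\infty$, then (1), cut off outside an absorbing ball, has an inertial manifold [FST88, Mi91]. This covers intervals and squares. For the cube $(0,\pi)^d$ and the torus $(\mathbb R/2\pi\mathbb Z)^d$ with $d\ge3$ we have $G\le3$, since every positive integer congruent to 1 or 2 modulo 4 is a sum of three squares.

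Mallet-Paret and Sell [MS88] proved that scalar equations on the three-dimensional cube still have inertial manifolds. In the opposite direction, *normally hyperbolic* inertial manifolds may be absent for scalar equations on the four-dimensional cube [MSS93] and for systems on the three-dimensional cube [Ro00, Ro16]. These results leave room for inertial manifolds that are not normally hyperbolic. Examples with no Lipschitz inertial manifold at all were given by Eden, Kalantarov and Zelik [EKZ13] for abstract equations with a nonlocal nonlinearity, and by Kostianko and Zelik [KZ18] for systems whose nonlinearity depends on $u_x$. To our knowledge, no such example was known in the class (1).

Our starting point is a finite-dimensional idea. Turaev [Tu96] showed that two homoclinic orbits meeting the same strong-stable leaf cannot lie in a common center manifold (see also [BC16]). Li [Li17] used this obstruction constructively. He imposed such a coincidence on two Shilnikov loops and obtained heterodimensional cycles, which a three-dimensional reduction would forbid. To forbid a reduction to *any* finite dimension, we ask for a coincidence on strong-stable leaves of every codimension.

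**Coincidence Condition.** There are two distinct solutions $p,v$ on $\mathcal A$ such that
$$\lim_{t\to+\infty}t^{-1}\ln\|v(t)-p(t)\|=-\infty .$$

The use of superexponential convergence against inertial manifolds is due to [EKZ13], and passing a solution from one Fourier mode to the next is a classical device in counterexamples to unique continuation (see [Me92]). Our task is to do this with one smooth local nonlinearity that does not depend on time. We show that ordinary chaotic kinetics can drive the process.

Let $g:\mathbb R^m\to\mathbb R^m$ be a smooth dissipative vector field with flow $\varphi_t$. Its orbits are the spatially constant solutions of (1) with $f=g$. For a saddle periodic orbit $L$ of $g$, denote by $\chi^u(L)$ its largest Lyapunov exponent and by $\chi^s(L)$ its largest negative one, and put $\chi(L)=\chi^u(L)-\chi^s(L)$.

**Mismatch Condition.** The field $g$ has two saddle periodic orbits $L_0,L_1$, joined by transverse heteroclinic orbits in both directions, such that
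$$\chi(L_1)-\chi(L_0)>2\nu G .$$

This condition is open in $g$. It implies that, arbitrarily high in the spectrum, there are pairs of modes whose decay rates are ordered differently at $L_0$ and at $L_1$. It plays here the role that the difference of indices plays in a heterodimensional cycle.

## 2 Results

Fix a ball $\Omega_0$ with compact closure in $\Omega$.

**Theorem 1.** *Let $g$ satisfy the mismatch condition. For every integer $q$ there are functions $h\in C_c^\infty(\Omega_0\times\mathbb R^m,\mathbb R^m)$, with arbitrarily small $C^q$ norm, such that system (1) with $f=g+h$ satisfies the coincidence condition. Moreover:*

*(a) the attractor $\mathcal A$ is not contained in any finite-dimensional Lipschitz submanifold of $L^2$, so there is no inertial manifold;*

*(b) no injective Hölder map from $\mathcal A$ to a Euclidean space takes the solutions on $\mathcal A$ to solutions of an ordinary differential equation with Lipschitz right-hand side.*

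Let us explain the method. We take an orbit $p$ of $g$ that stays alternately near $L_1$ and $L_0$ for longer and longer times, and a second orbit on the same stable leaf. At the end of each stay, the difference of the two solutions is very close to a single mode. A small perturbation then adds to it a tiny amount of another mode, and cancels the remaining low modes exactly. The new mode is chosen to decay more slowly than the old one during the next stay, so it takes over. Because of the mismatch, a stay at $L_1$ followed by a stay at $L_0$ can raise the wave number.

Each perturbation must act on one passage of $p$ only. To arrange this, we write the number $n$ into the symbolic code of the $n$-th passage. The passage is then isolated at the scale $e^{-O(n)}$, while the perturbation it needs has size $e^{-bn^2}$. Hence the sum of all the perturbations is $C^\infty$.

The mismatch condition can be obtained from a single homoclinic loop, with an explicit bound on the diffusion.

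**Theorem 2.** *Let $m=3$. Suppose that $g$ has a homoclinic loop to a saddle-focus with eigenvalues $\gamma$ and $-\lambda\pm i\omega$, where $0<\lambda<\gamma$ and $\omega\neq0$, and that*
$$2\nu G<\min(\lambda,\gamma-\lambda).$$
*Then $g$ is a $C^\infty$ limit of dissipative nonlinearities $f(x,u)$ for which (1) satisfies the coincidence condition, (a) and (b).*

On the cube $(0,\pi)^3$ it is enough that $6\nu<\min(\lambda,\gamma-\lambda)$. As a consequence we can describe all the domains on which the reduction is always possible.

**Theorem 3.** *Fix $\Omega$ and $\nu$. Every dissipative system (1) has an inertial manifold if and only if $G(\Omega)=\infty$. If $G(\Omega)<\infty$, there is a counterexample with three components. On the cube and on the torus of dimension $d\ge3$ there is also a counterexample with $d+3$ components in which $f$ does not depend on $x$.*

## 3 Proofs

### 3.1 Proof of Theorem 1

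We first construct the orbit $p$ and the tubes that will carry the perturbation. Next we choose the modes and show how to control finitely many of them inside a tube. We then construct $v$ and $h$ together by induction, and finally deduce (a) and (b). We write $\chi_i^u=\chi^u(L_i)$ and $\chi_i^s=\chi^s(L_i)$.

#### 3.1.1 Construction of the orbit $p$

By the Birkhoff–Smale theorem (see [KH95]), the orbits $L_0,L_1$ lie in a compact hyperbolic set $\Lambda$ of $g$, with splitting $E^s\oplus\mathbb Rg\oplus E^u$, which has the following form. There is a compact cross-section $\Sigma$ meeting every orbit of $\Lambda$, such that $K=\Lambda\cap\Sigma$ lies in the interior of $\Sigma$ and the first return map $F:K\to K$ is conjugate to the shift on $\{0,1\}^{\mathbb Z}$. The orbit $L_i$ has the constant code $i$.

To get this form, represent a horseshoe containing $L_0,L_1$ by a graph in which they are disjoint simple cycles, and mark one vertex on each cycle. Keep the concatenations of these cycles and of a shortest path in each direction between the marked vertices, and record the visits to those vertices.

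Shrinking $\Sigma$, choose $\tau>0$ such that $(s,z)\mapsto\varphi_s(z)$ embeds $[-\tau,2\tau]\times\Sigma$. Denote the coordinates of a point $u$ in this flow box by $s(u)$ and $\pi(u)\in\Sigma$.

For $n\ge2$, let $i_n=1$ if $n$ is odd and $i_n=0$ if $n$ is even. Define the words
$$\mathsf m_n=00\,(10)^n\,0,\qquad \mathsf b_n=\mathsf m_n\,(i_n)^{n^2},$$
where powers mean repetition. Let $p(t)$ be the orbit with the code $\dots000\,\mathsf b_2\mathsf b_3\mathsf b_4\dots$. Isolated symbols 1 occur only inside the words $\mathsf m_n$, so each $\mathsf m_n$ occurs exactly once. Let $t_n$ be the time of the return at which $\mathsf b_n$ begins, and put
$$z_n=p(t_n),\qquad T_n=t_{n+1}-t_n-\tau .$$
Then $c_0n^2\le T_n\le n^2/c_0$ for some $c_0>0$, and $t_n\asymp n^3$ for large $n$.

The map $F$ is Lipschitz, and the two cylinders of $K$ are a positive distance apart. Hence there is $A>0$ such that, with $r_n=e^{-An}$,
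$$|z-z'|>2r_n\quad\text{if the codes of }z,z'\in K\text{ differ at one of the places }0,\dots,2n+2. \tag{2}$$
We take $A$ so large that $r_2<\operatorname{dist}(K,\partial\Sigma)$, and define the tubes
$$U_n=\{\varphi_s(z):\ \tau/4\le s\le3\tau/4,\ z\in\Sigma,\ |z-z_n|\le r_n\}.$$

**Lemma 1.** *The tubes are pairwise disjoint, and $p(t)\notin U_n$ for $t\le t_n$. There is $c>0$ such that, for $t\in[t_n,t_{n+1}]$,*
$$\operatorname{dist}(p(t),U_k)\ge c\,r_{n+1}$$
*for all $k\ne n$, and also for $k=n$ if $t\ge t_n+\tau$.*

*Proof.* The word $\mathsf m_k$ has length $2k+3$. By (2), every return $z\ne z_k$ of $p$ satisfies $|z-z_k|>2r_k$. This proves the first sentence.

Now let $z$ be a return at a time in $[t_n,t_{n+1})$. If $k>n$, the code of $z_k$ begins with $00(10)^{n+1}$ and that of $z$ does not, so $|z-z_k|>2r_{n+1}$. Thus, for every $k$ with $z_k\ne z$, the point $z$ is at distance at least $r_{n+1}$ from the ball of radius $r_k$ about $z_k$. If $p(t)$ is within a small fixed distance of $U_k$, then $0<s(p(t))<\tau$ and $\pi(p(t))$ is such a return. The estimate follows because $\pi$ is Lipschitz. ∎

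Put $M_n=D\varphi_{T_n}(p(t_n+\tau))$.

**Lemma 2.** *For $\sigma\in\{s,u\}$ we have $\|M_n|_{E^\sigma}\|=\exp\big((\chi^\sigma_{i_n}+o(1))T_n\big)$ as $n\to\infty$.*

*Proof.* Let $Q$ be the monodromy of $L_{i_n}$ on $E^\sigma$, with spectral radius $\varrho$, and let $\epsilon>0$. A product of $k$ matrices sufficiently close to $Q$ has norm between $C^{-1}e^{-\epsilon k}\varrho^k$ and $Ce^{\epsilon k}\varrho^k$. The upper bound follows by using an adapted norm. The lower bound follows by using an invariant cone around the sum of the generalized eigenspaces of maximal modulus.

Remove from $\mathsf b_n$ the word $\mathsf m_n$ and $n$ symbols at each end of the constant block. As $n\to\infty$, the remaining returns converge uniformly to $L_{i_n}$. So the corresponding derivatives on $E^\sigma$ converge to $Q$, and the return times converge to the period. The removed returns change the norm by a factor $e^{O(n)}$ and the time by $O(n)$. ∎

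#### 3.1.2 Choice of the modes

The linearization of (1), with $f=g$, along an orbit in $\Lambda$ has the solutions $e^{-\mu_kt}e_k(x)D\varphi_t\,\xi$. For $\xi\in E^\sigma$ we call such a solution a mode of type $(\sigma,k)$. The slowest decay rate of this type at $L_i$ is $\mu_k-\chi_i^\sigma$.

Fix $\kappa>0$ with
$$2\kappa\le\chi(L_1)-\chi(L_0)-2\nu G,\qquad \kappa\le-\chi_1^s .$$

**Lemma 3.** *For every $l\ge0$ there is $k=k(l)\ge l$ such that*
$$\mu_l-\chi_1^s\ \ge\ \mu_k-\chi_1^u+\kappa,\qquad \mu_k-\chi_0^u\ \ge\ \mu_{l'}-\chi_0^s+\kappa\quad(l'=l,\,l+1).$$

*Proof.* Take the largest $k$ with $\mu_k-\mu_l\le\chi(L_1)-\kappa$. Then $k\ge l$, and the first inequality holds. By maximality, $\mu_k-\mu_l>\chi(L_1)-\kappa-\nu G$. Hence
$$\mu_k-\mu_{l'}>\chi(L_1)-\kappa-2\nu G\ge\chi(L_0)+\kappa,$$
which is the second inequality. ∎

Thus the type $(u,k(l))$ overtakes $(s,l)$ near $L_1$, while both $(s,l)$ and $(s,l+1)$ overtake $(u,k(l))$ near $L_0$.

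#### 3.1.3 Control inside a tube

Let $\Pi_N$ be the projection onto the modes $e_0,\dots,e_N$, and fix $j\le N$. By unique continuation, no eigenfunction vanishes on an open set. The same is true of a non-zero finite combination of eigenfunctions, since polynomials in $\Delta$ isolate its components in the eigenspaces. So the functions $e_je_0,\dots,e_je_N$ are linearly independent on $\Omega_0$. Choose $\psi_0,\dots,\psi_N\in C_c^\infty(\Omega_0)$ with
$$\int_\Omega\psi_a\,e_j\,e_{a'}=\delta_{aa'}\qquad(0\le a,a'\le N). \tag{3}$$

Fix a smooth function $\alpha\ge0$ with integral 1, supported in $(\tau/4,3\tau/4)$. Let $z\in K$, and let $\xi$ be a unit vector in $E^s(z)$ or $E^u(z)$. These bundles are uniformly transverse to $g$, which spans the kernel of $D\pi$. So there is a linear functional $\ell$, of uniformly bounded norm, with $\ell(D\pi(z)\xi)=1$. For $c=(c_0',\dots,c_N')\in(\mathbb R^m)^{N+1}$, define in the flow box
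$$H_c(x,u)=\alpha(s(u))\;\ell(\pi(u)-z)\sum_{a=0}^N\psi_a(x)\,D\varphi_{s(u)}(z)\,c_a' .$$
This function vanishes on the orbit segment through $z$.

**Lemma 4.** *There is a constant $C=C(j,N)$, independent of $z$ and $\xi$, with the following property. Let $0<\delta\le\epsilon\le1/C$, and let $R\in\mathcal C$ and $Y\in\Pi_N\mathcal C$ have norm at most $\epsilon$. Then there is $c$ with $|c|\le C\epsilon$ such that the solution $\varphi_t(z)+w(t)$ of (1) with $f=g+H_c$ and $w(0)=\delta(e_j\xi+R)$ satisfies $\|w(t)\|\le C\delta$ on $[0,\tau]$, and*
$$w(\tau)=\delta\big(e^{-\mu_j\tau}e_j\,D\varphi_\tau(z)\xi+Y+Z\big),\qquad \Pi_NZ=0,\quad\|Z\|\le1 .$$

*Proof.* The constants below depend only on $j$ and $N$. Assume $|c|\le1$. For small $\epsilon$, Gronwall's inequality gives $\|w(t)\|=O(\delta)$ on $[0,\tau]$, so the solution stays in the flow box.

Put $V=\delta^{-1}D\varphi_t(z)^{-1}w$. Since $D\pi(\varphi_t(z))D\varphi_t(z)=D\pi(z)$, Taylor's formula gives
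$$V_t=\nu\Delta V+\alpha(t)\,\ell(D\pi(z)V)\sum_a\psi_a c_a'+O(\delta),\qquad V(0)=e_j\xi+R .$$
Hence $V(t)=e^{-\mu_jt}e_j\xi+O(\epsilon+|c|)$. Substituting this into Duhamel's formula, we get
$$V(\tau)=e^{-\mu_j\tau}e_j\xi+\int_0^\tau\alpha(t)e^{-\mu_jt}\,e^{(\tau-t)\nu\Delta}\Big(e_j\sum_a\psi_ac_a'\Big)dt+O(\epsilon+|c|^2).$$
By (3), for $a\le N$ the coefficient of $e_a$ in the integral is $\gamma_ac_a'$, where
$$\gamma_a=\int_0^\tau\alpha(t)\,e^{-\mu_jt-\mu_a(\tau-t)}\,dt>0 .$$

The required equality $\Pi_NV(\tau)=e^{-\mu_j\tau}e_j\xi+D\varphi_\tau(z)^{-1}Y$ therefore has the form $c=\mathcal R(c)$, where $\mathcal R$ is continuous and $|\mathcal R(c)|\le C'(\epsilon+|c|^2)$. For small $\epsilon$, the map $\mathcal R$ takes the ball $|c|\le2C'\epsilon$ into itself, so it has a fixed point by Brouwer's theorem. The remaining modes give $\|Z\|=O(\epsilon)$. ∎

We also need estimates outside the tubes. Choose $B\ge1$ bounding the first and second derivatives of $g$ in the 1-neighborhood of $\Lambda$. The heat semigroup is a contraction of $\mathcal C$. Let $p+w$ solve (1) with $f=g$ on $[t_n+\tau,t_{n+1}]$, put $w_0=w(t_n+\tau)$, and assume $e^{BT_n}\|w_0\|<1$. Gronwall's inequality and Duhamel's formula give
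$$\|w(t)\|\le e^{BT_n}\|w_0\|,\qquad \|w(t_{n+1})-S_nw_0\|\le e^{2BT_n}\|w_0\|^2, \tag{4}$$
where $S_n=e^{T_n\nu\Delta}M_n$. Since $e^{\nu\Delta}$ is bounded from $L^2$ to $\mathcal C$, for $T_n\ge1$ we also have
$$\|S_nZ\|\le C'(N)\,e^{(B-\mu_{N+1})T_n}\|Z\|\qquad\text{if }\Pi_NZ=0. \tag{5}$$

#### 3.1.4 Existence of the solution $v$

For each $l$, choose $N=N(l)\ge\max(k(l),l+1)$ with $\mu_{N+1}\ge\mu_{k(l)}+2B$. Let $C_l$ be a common upper bound for the following quantities:

- the numbers $N+1$ and $\mu_{k(l)}+B$, and the norms $\|e_a\|$ for $a\le N$;
- the constant $C'(N)$ in (5);
- for $j=l$ and $j=k(l)$, the constant $C(j,N)$ of Lemma 4 and the $C^{q+l}$ norms of the functions $\psi_a$.

We raise the level $l$ so slowly that these constants do not matter. Take a large odd $n_0$ with $C_0\le\sqrt{n_0}$, and put $l_{n_0}=0$. Put $l_{n+1}=l_n+1$ if $n$ is even and $C_{l_n+1}\le\sqrt n$. Otherwise put $l_{n+1}=l_n$. Then
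$$C_{l_n}\le\sqrt n\quad(n\ge n_0),\qquad l_n\to\infty .$$

Let $(\sigma_n,j_n)=(s,l_n)$ for odd $n$, and $(\sigma_n,j_n)=(u,k(l_n))$ for even $n$. During the $n$-th stay, the old and the new mode have the decay rates
$$a_n=\mu_{j_n}-\chi_{i_n}^{\sigma_n},\qquad a_n'=\mu_{j_{n+1}}-\chi_{i_n}^{\sigma_{n+1}} .$$
Lemma 3 and the choices of $\kappa$ and $N$ give
$$a_n-a_n'\ge\kappa,\qquad \kappa\le a_n\le\sqrt n,\qquad a_n\le\mu_{N(l_n)+1}-B,\qquad a_n\to\infty. \tag{6}$$

Put $b=\kappa c_0/12$. We construct $v=p+w$ so that, for all $n\ge n_0$,
$$w(t_n)=\delta_n(e_{j_n}\xi_n+R_n),\qquad\|R_n\|\le e^{-bn^2},\qquad 0<\delta_n\le e^{-bn^3}, \tag{7}$$
where $\xi_n$ is a unit vector in $E^{\sigma_n}(z_n)$.

We begin with an ordinary coincidence. In the code of $z_{n_0}$, replace the symbol 0 at the place $-J$ by 1, where $J$ is large, and let $z^J\in K$ be the resulting point. It has the same future code as $z_{n_0}$ and tends to $z_{n_0}$ as $J\to\infty$. So there are times $s_J\to0$ such that $\varphi_{s_J}(z^J)$ lies in the local strong-stable manifold of $z_{n_0}$. This point differs from $z_{n_0}$, because the two codes are not shifts of each other. Define
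$$v(t)=\varphi_{t-t_{n_0}+s_J}(z^J)\qquad(t\le t_{n_0}).$$
The strong-stable manifold is tangent to $E^s$ and $e_0$ is constant, so (7) holds at $n=n_0$ when $J$ is large. By (2), this half-orbit misses all $U_n$ with $n\ge n_0$, since the word $\mathsf m_n$ does not begin at a negative place of the code of $z^J$.

**Lemma 5.** *Let $n_0$ be large enough, and assume (7) at some $n\ge n_0$. Then there is a function $H_c$, built from $z_n,\xi_n,j_n$ and $N(l_n)$, with $|c|\le\sqrt n\,e^{-bn^2}$ and the following property. Continue $v$ using $f=g+H_c$ on $[t_n,t_n+\tau]$ and $f=g$ on $[t_n+\tau,t_{n+1}]$. Then (7) holds at $n+1$, with*
$$\delta_{n+1}=\delta_n\,e^{-(a_n-\kappa/2)T_n},\qquad\text{and}\qquad\|w(t)\|\le\sqrt n\,e^{BT_n}\delta_n\ \text{ on }[t_n,t_{n+1}]. \tag{8}$$

*Proof.* Put $\Theta=e^{-(a_n-\kappa/2)T_n}$. Let $\eta$ be a unit vector in $E^{\sigma_{n+1}}(p(t_n+\tau))$ that is stretched most by $M_n$. Define
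$$\xi_{n+1}=\frac{M_n\eta}{|M_n\eta|},\qquad Y=\frac{\Theta\,e^{\mu_{j_{n+1}}T_n}}{|M_n\eta|}\;e_{j_{n+1}}\eta .$$
Then $S_nY=\Theta\,e_{j_{n+1}}\xi_{n+1}$. By Lemma 2 and (6),
$$\|Y\|\le\sqrt n\,e^{(a_n'-a_n+\kappa/2+o(1))T_n}\le e^{-\kappa T_n/3}\le e^{-bn^2}.$$
The term $o(1)$ comes from Lemma 2 and does not depend on the levels $l_n$.

Apply Lemma 4 with this $Y$, with $\delta=\delta_n$ and with $\epsilon=e^{-bn^2}$, and then apply (4). This gives the bound on $w$ in (8). It also gives
$$w(t_{n+1})=\delta_n\Theta\,(e_{j_{n+1}}\xi_{n+1}+R_{n+1}),$$
where $R_{n+1}$ is a sum of three terms.

1. The old mode contributes at most $\sqrt n\,e^{-(a_n-o(1))T_n}/\Theta=\sqrt n\,e^{-(\kappa/2-o(1))T_n}$, by Lemma 2.
2. The high modes $Z$ contribute at most $\sqrt n\,e^{-a_nT_n}/\Theta=\sqrt n\,e^{-\kappa T_n/2}$, by (5) and (6).
3. The nonlinear remainder in (4) contributes at most $n\,\delta_ne^{(2B+a_n)T_n}\le\exp(-bn^3+O(n^{5/2}))$.

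Since $\kappa T_n/2\ge6bn^2$, their sum is less than $e^{-b(n+1)^2}$ for large $n$. Finally, $a_n\ge\kappa$ gives $\delta_{n+1}\le e^{-bn^3-6bn^2}\le e^{-b(n+1)^3}$. ∎

It remains to combine the controls into one autonomous nonlinearity. Let $\beta$ be a smooth function on $\mathbb R^m$, supported in the unit ball and equal to 1 on the ball of radius $1/2$. With the function $H_c$ of the $n$-th step, put
$$h_n(x,u)=\beta\Big(\frac{\pi(u)-z_n}{r_n}\Big)H_c(x,u),\qquad h=\sum_{n\ge n_0}h_n .$$
The function $h_n$ is supported in $\Omega_0\times U_n$. For every $q'\le q+l_n$ we have
$$\|h_n\|_{C^{q'}}\le\mathrm{const}(q')\;n^{3/2}\,e^{Aq'n-bn^2}.$$
Since $l_n\to\infty$, the series converges in every $C^{q'}$, and $\|h\|_{C^q}\to0$ as $n_0\to\infty$. Its support is compact in $\bar\Omega_0\times\mathbb R^m$. Carrying out the construction in a smaller ball, we may assume that it is compact in $\Omega_0\times\mathbb R^m$. In particular, $f=g+h$ is dissipative.

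By Lemma 1, the orbit $p$ meets $U_n$ only along the segment through $z_n$, where $h_n$ vanishes. So $p$ solves (1).

By (7) and (8), on $[t_n,t_{n+1}]$ we have $\|w(t)\|\le\exp(-bn^3+O(n^2))$, which is much smaller than $r_{n+1}$. Lemma 1 then shows that the values of $v$ avoid all the tubes during this interval, except for $U_n$ during $[t_n,t_n+\tau]$. During that time the cut-off $\beta$ equals 1 on the values of $v$. So $v$ solves (1) too.

Both solutions are bounded on $\mathbb R$, hence lie on $\mathcal A$, and they are distinct by (7). By (8),
$$\ln\|w(t)\|\le-\sum_{i=n_0}^{n-1}(a_i-\kappa/2)T_i+O(n^2)\qquad(t_n\le t\le t_{n+1}).$$
Since $a_i\to\infty$, $T_i\asymp i^2$ and $t_n\asymp n^3$, the coincidence condition follows.

#### 3.1.5 Non-existence of a finite-dimensional reduction

Suppose that $\mathcal A$ lies in a finite-dimensional Lipschitz submanifold of $L^2$. Along a subsequence, $p(t_n)$ and $v(t_n)$ converge to the same point of $\mathcal A$. Near this point the submanifold is a Lipschitz graph. So there are a bounded projection $\Pi$ of finite rank and a constant $C$ such that
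$$\|w(t_n)\|_{L^2}\le C\,\|\Pi w(t_n)\|_{L^2}$$
along the subsequence. But by (7), and because $j_n\to\infty$, the functions $w(t_n)/\delta_n$ converge weakly to zero while their $L^2$ norms tend to 1. This contradiction proves (a).

Suppose that a map $\Phi$ as in (b) exists. Two distinct solutions of a Lipschitz equation approach each other at most exponentially, so $|\Phi(v(t))-\Phi(p(t))|\ge ce^{-Ct}$ for $t\ge0$. Since $\Phi$ is Hölder, this contradicts the coincidence condition. Theorem 1 is proved.

### 3.2 Proof of Theorem 2

By Theorem 1, it is enough to obtain the mismatch condition by arbitrarily $C^\infty$-small, compactly supported perturbations of $g$. We first create a homoclinic tangency, and then find a periodic orbit with a smaller value of $\chi$ near it. Tangencies near a Shilnikov loop go back to [OS87], and the second step uses the setting of [GS72]. We give the arguments because we need the values of the exponents.

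#### 3.2.1 Existence of the orbit $L_1$ with a homoclinic tangency

Perturb $g$, keeping the loop, so that $\rho=\lambda/\gamma$ is irrational. The eigenvalues are then non-resonant, so the flow near the equilibrium is linear in suitable smooth coordinates [St58]. On the usual cross-section, with coordinates $(x,y)$ in which the stable manifold is $\{y=0\}$, the Poincaré map is
$$(x,y)\mapsto\Psi\big(x\,y^{\rho-i\omega/\gamma}\big)+(0,\zeta),\qquad y>0 .$$
Here $\Psi:\mathbb C\to\mathbb R^2$ is a local diffeomorphism with $\Psi(0)=(1,0)$. The small parameter $\zeta$ splits the loop and is realized by a perturbation in a flow box. The return time is $\gamma^{-1}\ln(1/y)+O(1)$, and the second coordinate of the image is
$$\zeta+A_0\,x\,y^\rho\cos\big(\tfrac\omega\gamma\ln\tfrac1y+\eta_0\big)+O(y^{2\rho}),\qquad A_0\ne0 .$$

Let $y_j\to0$ be the zeros of this cosine. We use the standard description of Shilnikov's fixed points ([Sh65]; see also Lemmas 1 and 6 of the arXiv version of [Li17]). For large $j$ and $0\le\zeta\le2y_j$, there is a saddle fixed point $P$ at height $y_j(1+o(1))$. Its local stable manifold is a graph over the whole $x$-interval, also at height $y_j(1+o(1))$. Its unstable manifold contains an arc that crosses $\{y=0\}$ transversely. All these objects depend continuously on $\zeta$.

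The trace and the determinant at $P$ have orders $y_j^{\rho-1}$ and $y_j^{2\rho-1}$, so the multipliers have orders $y_j^{\rho-1}$ and $y_j^{\rho}$. Hence the periodic orbit $L_1$ through $P$ has exponents close to $\gamma-\lambda$ and $-\lambda$. Fix $j$ so large that, for all these $\zeta$,
$$2\nu G<\min(\chi_1^u,-\chi_1^s). \tag{9}$$

Parametrize the unstable arc by $y=t>0$. Its image is a spiral winding onto $(1,\zeta)$. As in [Li17], we move the center of the spiral across a stable manifold. The height of the spiral above $W^s_{loc}(P)$ is
$$H_0(\zeta)+A_1(\zeta)\,t^\rho\cos\big(\tfrac\omega\gamma\ln\tfrac1t+\eta_1(\zeta)\big)+o(t^\rho),\qquad A_1\ne0,$$
and this expansion can be differentiated twice in $\ln t$. So the height has non-degenerate maxima at arbitrarily small values of $t$, which depend continuously on $\zeta$. Since $H_0(0)<0<H_0(2y_j)$, one of these maxima equals zero for some $\zeta$. This is a quadratic homoclinic tangency of $L_1$.

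#### 3.2.2 Existence of the orbit $L_0$

Perturb again, keeping the tangency and (9), so that the multipliers $\sigma_s,\sigma_u$ of $P$ are non-resonant. In suitable smooth coordinates near $P$, the return map is $(X,Y)\mapsto(\sigma_sX,\sigma_uY)$. The homoclinic excursion takes a neighborhood of $(0,1)$ to a neighborhood of $(1,0)$. With $Y=1+Y'$, it is given by
$$\bar X=1+aX+a'Y'+O(X^2+Y'^2),\qquad \bar Y=\epsilon+cX+c'Y'^2+O(X^2+|XY'|+|Y'|^3),$$
where $a'cc'\ne0$. The parameter $\epsilon$ is realized by a small perturbation along the excursion.

By (9), we can choose $\vartheta$ with $2\nu G<2\vartheta<\min(\chi_1^u,-\chi_1^s)$. Let $T$ be the period of $L_1$. For large $n$ put
$$\theta=e^{-\vartheta Tn},\qquad\epsilon=-c'\theta^2 .$$
Then $|\sigma_s|^n+|\sigma_u|^{-n}=o(\theta^2)$. On the rectangle $\mathcal D=\{|X|\le2|\sigma_s|^n,\ \theta/2\le Y'\le2\theta\}$ we have
$$\bar Y=c'(Y'^2-\theta^2)+o(\theta^2),\qquad\partial\bar Y/\partial Y'=2c'Y'(1+o(1)).$$

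Let $\mathcal F$ be the excursion followed by $n$ turns around $L_1$. Call a curve *vertical* if it joins the bottom of $\mathcal D$ to the top and $|dX|\le\theta^2|dY'|$ along it. Call it *horizontal* if it joins the two sides and $|dY'|\le\theta^{-3/2}|dX|$. The formulas above give two facts.

1. The excursion takes a vertical curve to a curve that crosses $\{\bar Y=0\}$ transversely, with $|d\bar X/d\bar Y|=O(\theta^{-1})$. The $n$ turns multiply this slope by $|\sigma_s/\sigma_u|^n=o(\theta^4)$. So the image under $\mathcal F$ contains a vertical curve.
2. The preimage in $\mathcal D$ of a horizontal curve is a graph over the whole $X$-interval, with slope $O(\theta^{-1})$. So it is horizontal.

Vertical vectors are expanded by $\mathcal F$ and horizontal vectors by $\mathcal F^{-1}$. By the graph transform, $\mathcal F$ has a saddle fixed point in $\mathcal D$ with a vertical unstable curve and a horizontal stable curve. The image of the first crosses $W^s_{loc}(P)=\{Y=0\}$ transversely, and the second crosses $W^u_{loc}(P)=\{X=0\}$ transversely. So the corresponding periodic orbit $L_0$ is joined to $L_1$ by transverse heteroclinic orbits in both directions.

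The trace and the determinant of $D\mathcal F$ at this point have orders $\theta|\sigma_u|^n$ and $|\sigma_s\sigma_u|^n$. So the multipliers have orders $\theta|\sigma_u|^n$ and $\theta^{-1}|\sigma_s|^n$. The period of $L_0$ is $nT(1+o(1))$. Therefore
$$\chi(L_1)-\chi(L_0)\to2\vartheta>2\nu G\qquad(n\to\infty),$$
while $\epsilon\to0$. The mismatch condition holds for large $n$, and Theorem 2 is proved.

### 3.3 Proof of Theorem 3

Let $G=\infty$. After $f$ is cut off outside an absorbing ball, it defines a globally Lipschitz map of $L^2$, with some constant $B$. By [Mi91], an inertial manifold exists as soon as $\mu_{N+1}-\mu_N>2B$ for one $N$, and there is such an $N$.

Let $G<\infty$. Take a dissipative field $g$ on $\mathbb R^3$ with a saddle-focus loop and $0<\lambda<\gamma$. Multiplying $g$ by a large constant, we get $2\nu G<\min(\lambda,\gamma-\lambda)$. By Section 3.2, we can perturb $g$ so that the mismatch condition holds. Theorem 1 then gives a counterexample $f=g+h$ with three components.

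On the cube $(0,\pi)^d$, the map $x\mapsto(\cos x_1,\dots,\cos x_d)$ is a diffeomorphism onto $(-1,1)^d$. Since $h$ has compact support, we can write $h(x,u)=\tilde h(\cos x_1,\dots,\cos x_d,u)$ with $\tilde h\in C_c^\infty$. Let $\tilde g$ be a dissipative field on $\mathbb R^d$ with $\tilde g(\theta)=\nu\theta$ for $|\theta|\le\sqrt d$. The system
$$u_t=\nu\Delta u+g(u)+\tilde h(\theta,u),\qquad\theta_t=\nu\Delta\theta+\tilde g(\theta)$$
is dissipative and does not contain $x$. Its second equation has the stationary solution $\theta=(\cos x_1,\dots,\cos x_d)$. So $(p,\theta)$ and $(v,\theta)$ lie on its attractor, and Section 3.1.5 applies to them. Their even extensions solve the same system on the torus. Theorem 3 is proved.

## 4 Discussion

We have shown that the spectral gap condition cannot be removed for reaction–diffusion systems. The counterexamples accumulate on every member of an open set of ordinary kinetics, and a Shilnikov loop together with one inequality on its eigenvalues is enough to find them.

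The coincidence condition has infinite codimension, and we do not claim that it persists. It is natural to ask whether the absence of an inertial manifold is Baire generic in some open set of systems. Our construction also needs a horseshoe in the kinetics, and hence three components. It leaves open the case of two components on the three-dimensional cube, and the case of scalar equations in dimension four, for which only the obstruction of [MSS93] is available. It does not apply to the two-dimensional Navier–Stokes equations, whose nonlinearity cannot be perturbed locally in phase space.
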